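\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\preper}{\mathrm{preper}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Dynamical Canonical Heights and Runge's Method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove a lower bound for the canonical height attached to $T^d+b$ that is linear in the height of $b$ and decays polynomially in the degree of the point. Here $d$ is a prime power and $b$ runs over the integers of a number field. Up to the value of the exponent, this is a joint form of the dynamical conjectures of Lehmer and of Lang for these polynomials. Earlier bounds were either not uniform in $b$ or exponentially small in the degree. If $b$ runs over all algebraic integers, our bound decays quasi-polynomially. The main step is to place a point of small height on a plane curve whose iterates have small Mahler measure. We construct the curve with Runge's method if $b$ has large height, and with a Frobenius congruence in two variables if it does not.
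\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Two conjectures govern how small the canonical height of a wandering point can be. The Dynamical Lehmer Conjecture, Conjecture~3.25~\cite{Silverman}, fixes the map and lets the degree of the point grow. The Dynamical Lang Conjecture, Conjecture~4.98~\cite{Silverman}, fixes the number field and lets the map vary. In this paper both vary at once.

We first fix some terminology. Let $d\ge 2$ be an integer, let $b\in\IQbar$, and set $f_b=T^d+b$. The $n$-th iterate of $f_b$ is $f_b^{(n)}$. A number $\alpha\in\IQbar$ is \emph{preperiodic} if its forward orbit under $f_b$ is finite, and \emph{wandering} if not. In the first case the orbit consists of a tail of length $\preper(\alpha)$ and a cycle of length $\per(\alpha)$. Let $h$ be the absolute logarithmic Weil height. The \emph{canonical height}
\[
  \hat h_b(\alpha)=\lim_{n\to\infty}d^{-n}h\bigl(f_b^{(n)}(\alpha)\bigr)
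\]
is positive if and only if $\alpha$ is wandering. For the polynomials $f_b$, both conjectures would follow from the inequality
\begin{equation}
  \label{eq:hybrid}
  \hat h_b(\alpha)\ge c(d)\,\frac{\max\{1,h(b)\}}{[\IQ(b,\alpha):\IQ]}
\end{equation}
for all wandering $\alpha$, with $c(d)>0$.

Our first result is (\ref{eq:hybrid}) for integral parameters, up to the exponent of the degree. It is a special case of Theorem~\ref{thm:main} below.

\begin{theorem}
  \label{thm:integers}
  Let $d$ be a prime power. There exists $c=c(d)>0$ such that
  \[
    \hat h_b(\alpha)\ge\frac{\max\{1,h(b)\}}{(2[\IQ(\alpha):\IQ])^{c}}
  \]
  for all $b\in\IZ$ and all $\alpha\in\IQbar$ that are wandering under $T^d+b$.
\end{theorem}

Let us compare this with earlier work. For fixed $b$ and $d$ a prime power, Habegger and Schmidt~\cite{HS} proved a lower bound of order $D^{-2}$ in the degree $D$, provided that $0$ is periodic. Mello~\cite{Mello} then obtained $c_1D^{-1}\exp(-c_2\sqrt{\log 3D})$ for all monic integral polynomials of Frobenius type. His bound is stronger than ours in $D$. But in both results the constants depend on the polynomial.

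In the other direction, Ingram~\cite{Ingram} proved a lower bound that is linear in $h(b)$. His constant depends on the number field and on the number of places where $b$ is not integral. Looper~\cite{Looper} treated general polynomials. These arguments, as well as Baker's~\cite{Baker}, show that an orbit cannot contain many points of small height. The number of points they allow grows at least linearly in $D$, and each step along the orbit multiplies the height by $d$. So the resulting lower bounds decay at least exponentially in $D$. To our knowledge, no better dependence on $D$ was known uniformly in $b$. For elliptic curves the group law removes this difficulty, see the work of David~\cite{David} and Petsche~\cite{Petsche}.

Our general result allows algebraic parameters with denominators. We let $s(b)$ be $1$ plus the number of prime numbers above which $b$ is not integral. So $s(b)=1$ for an algebraic integer.

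\begin{theorem}
  \label{thm:main}
  Let $d$ be a power of a prime $p$. Let $b\in\IQbar$ be integral at one or more places of $\IQ(b)$ above $p$, and set $s=s(b)$. If $\alpha\in\IQbar$ is wandering and $D=[\IQ(b,\alpha):\IQ]$, then
  \[
    \hat h_b(\alpha)\ge\frac{\max\{1,h(b)\}}{(2sD)^{c\sqrt s}},
  \]
  where $c>0$ depends only on $d$ and $[\IQ(b):\IQ]$.
\end{theorem}

We can also let the degree of $b$ grow, at the price of a quasi-polynomial bound. The next theorem covers all the postcritically finite parameters of Theorem~1.1~\cite{HS} with a single constant.

\begin{theorem}
  \label{thm:allintegers}
  Let $d$ be a prime power. There exists $c=c(d)>0$ with the following property. If $b$ is any algebraic integer, $\alpha\in\IQbar$ is wandering, and $D=[\IQ(b,\alpha):\IQ]$, then
  \[
    \hat h_b(\alpha)\ge\max\{1,h(b)\}\exp\bigl(-c(\log 2D)^9\bigr).
  \]
\end{theorem}

These theorems rest on a statement about parameters of large height. It needs neither that $d$ is a prime power nor that $b$ is integral, and it also applies to preperiodic points.

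\begin{theorem}
  \label{thm:large}
  Let $d\ge 2$. There exists $c=c(d)\ge 2$ with the following property. Let $b,\alpha\in\IQbar$, $s=s(b)$, and $D=[\IQ(b,\alpha):\IQ]$. Suppose
  \begin{equation}
    \label{eq:large}
    h(b)\ge c\,s\log(2sD).
  \end{equation}
  Then
  \begin{enumerate}
  \item[(i)] either $\alpha$ is wandering and $\hat h_b(\alpha)\ge h(b)(2sD)^{-c}$,
  \item[(ii)] or $\alpha$ is preperiodic and $d^{\preper(\alpha)+\per(\alpha)}\le 16d^4sD$.
  \end{enumerate}
\end{theorem}

It is essential for us that (\ref{eq:large}) is only logarithmic in $D$. The range that it leaves out is then short enough to be handled by a congruence.

Habegger and Schmidt bound the degree of a periodic point from below by a linear function of its period, and they observe that this is sharp for $T^2$. Part (ii) shows that the degree is exponential in the period as long as it stays below a power of the parameter.

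\begin{corollary}
  \label{cor:preper}
  Let $d\ge 2$ and let $c$ be as in Theorem~\ref{thm:large}. If $b\in\IZ$ and $\alpha\in\IQbar$ is preperiodic under $T^d+b$, then
  \[
    [\IQ(\alpha):\IQ]\ge\min\left\{\frac{d^{\preper(\alpha)+\per(\alpha)}}{16d^4},\ \frac{|b|^{1/c}}{2}\right\}.
  \]
\end{corollary}

We do not reach the exponent $1$ in (\ref{eq:hybrid}). Doing so would solve Lehmer's classical problem. Nor do we obtain a polynomial bound for fixed $b$ and all $D$ when $d$ is not a prime power.

Here is the strategy. We regard $(b,\alpha)$ as a point of the plane, on which we iterate $(t,T)\mapsto(t,T^d+t)$. If $\hat h_b(\alpha)$ is very small, we construct a curve through $(b,\alpha)$ whose first iterates all have small Mahler measure. Looking at the fiber $t=0$, where the map is $T^d$, we then show that such a curve is preperiodic. So $\alpha$ is preperiodic too.

There are two constructions of the curve. At a place where $b$ is large, a point that escapes slowly is close to a Puiseux series in $1/b$. The series is determined by the itinerary of the point, and its coefficients do not involve $b$. As in Runge's method, see Bombieri's account~\cite{Bombieri}, a polynomial that vanishes to high order along these series must vanish at $(b,\alpha)$. Its size is independent of $b$, and two coprime polynomials of this size cannot meet at a parameter of large height. This forces the curves attached to $\alpha,f_b(\alpha),\ldots$ to be iterates of one another.

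If $h(b)$ is small and $d$ is a power of $p$, we use that $f_b$ lifts the Frobenius map. For $b$ in a fixed number field a discriminant suffices and no curve is needed. This use of Dobrowolski's congruence~\cite{Dobrowolski} is close to Mello's~\cite{Mello}. In general the Frobenius automorphism also moves $b$. But after translating a fixed point to the origin, the reduction of $f_b$ modulo $p$ no longer depends on $b$. So we can extrapolate with an auxiliary polynomial in two variables, in the manner of Amoroso and David~\cite{AD}.

Section~\ref{sec:local} contains local estimates. In Section~\ref{sec:curves} we study curves of small Mahler measure. We carry out Runge's method in Section~\ref{sec:runge} and treat parameters of small height in Section~\ref{sec:frobenius}. The results stated above are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:examples} has some examples.

\subsection{Notation}

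The integer $d\ge 2$ is fixed throughout. The constants $c_1,c_2,\ldots$ and those implicit in $\ll$ are positive and depend only on $d$. We abbreviate $h^*(b)=\max\{1,h(b)\}$ and $\alpha_j=f_b^{(j)}(\alpha)$.

A place $v$ of a number field $L$ is identified with the absolute value $|\cdot|_v$ that extends the usual or a $p$-adic absolute value of $\IQ$. When needed, we extend it to $\IQbar$ in some way. Its weight is $n_v=[L_v:\IQ_v]/[L:\IQ]$, so the weights above a given place of $\IQ$ add up to $1$. We set $\delta_v=1$ if $v$ is archimedean and $\delta_v=0$ if not, as well as
\[
  \lambda_{b,v}(z)=\lim_{n\to\infty}\frac{\log^+|f_b^{(n)}(z)|_v}{d^n}
  \quad\text{and}\quad
  \rho_v(b)=\frac1d\log^+|b|_v+\delta_v\log 2 .
\]
We omit $v$ when working with a single absolute value. If $b,\alpha\in L$, then
\[
  \hat h_b(\alpha)=\sum_vn_v\lambda_{b,v}(\alpha)
  \quad\text{and}\quad
  \sum_vn_v\rho_v(b)\le 2h^*(b).
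\]

We write $f=T^d+t\in\IZ[t,T]$. For $P\in\IZ[t,T]$ we let $\deg P$ be the degree in $T$, and we set $P\circ f=P(t,T^d+t)$.

We use Siegel's Lemma in the following form, a consequence of Theorem~2.9.19~\cite{BG}.

\begin{lemma}
  \label{lem:siegel}
  Let $L$ be a number field of degree at most $k$. Consider at most $E$ linear forms in $M>kE$ variables whose coefficients are integers of $L$. Suppose that the coefficients $a_i$ of each form satisfy $\sum_{v\mid\infty}n_v\log^+\max_i|a_i|_v\le\eta$. Then the forms have a common zero $x\in\IZ^M\smallsetminus\{0\}$ with
  \[
    \log\max_i|x_i|\le\frac{kE}{M-kE}(\eta+\log M).
  \]
\end{lemma}

\section{Bounding the Discriminant}
\label{sec:local}

In this section $b$ lies in $\IC$ or in a field with a nonarchimedean absolute value. We prove a version of Baker's inequality~\cite{Baker} that is explicit in $b$.

\begin{proposition}
  \label{prop:disc}
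  All elements $z_1,\ldots,z_q$ of the field satisfy
  \[
    \log\prod_{i\ne j}|z_i-z_j|\le 2q\sum_{i=1}^q\lambda_b(z_i)+c_1\,q\log(2q)\,\rho(b).
  \]
\end{proposition}

\begin{lemma}
  \label{lem:escape}
  If $\log|z|>\rho(b)$, then $\lambda_b(z)\ge\log|z|-\delta\log 2$. For all $z$ we have $\log^+|z|\le\lambda_b(z)+\rho(b)$.
\end{lemma}
\begin{proof}
  Suppose $\log|z|>\rho(b)$. Then $|b|<2^{-\delta d}|z|^d$ and $|z|>2^\delta$. Hence $|f_b(z)|\ge 2^{-\delta}|z|^d\ge|z|$. We iterate this inequality and obtain the first claim. The second claim follows from the first one and from $\lambda_b\ge 0$.
\end{proof}

Let $i\ge 0$ have the expansion $\sum_ji_jd^j$ in base $d$. Following Baker and Rumely~\cite{BR}, see also Section~2~\cite{HS}, we set
\[
  f_b^{[i]}=\prod_{j\ge 0}\bigl(f_b^{(j)}\bigr)^{i_j}.
\]
This polynomial is monic of degree $i$. We apply Lemma~\ref{lem:escape} to each factor and use $\lambda_b\circ f_b=d\lambda_b$. The result is
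\begin{equation}
  \label{eq:monomial}
  \log\bigl|f_b^{[i]}(z)\bigr|\le i\lambda_b(z)+d\ell\rho(b)
  \quad\text{if}\quad 0\le i<d^\ell .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
  The Vandermonde determinant of $z_1,\ldots,z_q$ is the determinant of $(f_b^{[i]}(z_j))$, where $0\le i<q$ and $1\le j\le q$. Let $\ell=\lceil(\log q)/\log d\rceil$. By (\ref{eq:monomial}), the logarithm of its absolute value is at most
  \[
    q\sum_j\lambda_b(z_j)+qd\ell\rho(b)+\delta\log q!.
  \]
  We multiply by $2$ and use $\delta\log 2\le\rho(b)$.
\end{proof}

\section{Curves of Small Mahler Measure}
\label{sec:curves}

Let $A\in\IZ[t,T]$ be non-zero with leading coefficient $a\in\IZ[t]$ as a polynomial in $T$. For $t\in\IC$ with $a(t)\ne 0$ let $x_i(t)$ be the roots of $A(t,T)$, listed with multiplicities. We define
\[
  \mm(A)=\int_{|t|=2}\Bigl(\log|a(t)|+\sum_i\lambda_t(x_i(t))\Bigr),
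\]
where the circle carries its rotation invariant probability measure. The integral is finite because $\lambda_t(z)-\log^+|z|$ is bounded for $|t|\le 2$. It is an average of the dynamical Mahler measures of Pi\~neiro, Szpiro, and Tucker~\cite{PST}. Up to normalization it is a canonical height over $\IQ(t)$ of the kind introduced by Moriwaki~\cite{Moriwaki}.

Clearly $\mm(AB)=\mm(A)+\mm(B)$. If $a\in\IZ[t]$ has leading coefficient $a_0$ and roots $\beta_i$, then Jensen's Formula gives
\begin{equation}
  \label{eq:jensen}
  \mm(a)=\log|a_0|+\sum_i\log\max\{2,|\beta_i|\}.
\end{equation}
In particular, $\mm(A)\ge\mm(a)\ge 0$. So $\mm$ does not increase when we pass to a divisor. If $a$ is the minimal polynomial of $b\in\IQbar$ over $\IZ$, then
\begin{equation}
  \label{eq:minpoly}
  \mm(a)\ge[\IQ(b):\IQ]\max\{\log 2,h(b)\}.
\end{equation}

By a \emph{curve} we mean an irreducible $A\in\IZ[t,T]$ with $\deg A\ge 1$. We call it \emph{preperiodic} if its roots in an algebraic closure of $\IQ(t)$ are preperiodic under $f$. The goal of this section is the following estimate.

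\begin{proposition}
  \label{prop:curves}
  If the curve $A$ is not preperiodic, then $\mm(A)\ge(2\deg A)^{-c_2}$.
\end{proposition}

\subsection{Iterates and Intersections}

Let $A$ be a curve and $\xi$ one of its roots. We let $A_j$ be the curve with root $f^{(j)}(\xi)$. It is unique up to sign. By the Gauss Lemma, all $Q\in\IZ[t,T]$ satisfy
\begin{equation}
  \label{eq:divides}
  A_j\mid Q\circ f\quad\Longleftrightarrow\quad A_{j+1}\mid Q.
\end{equation}
We take $Q=A_{j+1}$ and see that $A(b,\alpha)=0$ implies $A_j(b,\alpha_j)=0$ for all $j$.

\begin{lemma}
  \label{lem:iterate}
  We have $\mm(A_j)/\deg A_j=d^j\,\mm(A)/\deg A$.
\end{lemma}
\begin{proof}
  It is enough to treat $j=1$. Let $\xi_i$ be the roots of $A$, let $a$ be its leading coefficient, and set $B=a^d\prod_i(T-f(\xi_i))$. Take the absolute value attached to a prime element of $\IZ[t]$ and extend it to the algebraic closure. Then $\max\{1,|f(\xi_i)|\}=\max\{1,|\xi_i|\}^d$. So the Gauss norm of $B$ is the $d$-th power of the Gauss norm of $A$, which is $1$. Thus $B$ is a primitive polynomial over $\IZ[t]$. It follows that $B=\pm A_1^e$ with $e=\deg A/\deg A_1$. Finally, $\mm(B)=d\,\mm(A)$ by definition.
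\end{proof}

We call a non-zero $P\in\IZ[t,T]$ \emph{$\Lambda$-bounded} if
\[
  \log|P(t,z)|\le(\deg P)\lambda_t(z)+\Lambda
  \quad\text{for all $t,z\in\IC$ with $|t|=2$.}
\]
In this case $P\circ f$ is $\Lambda$-bounded too. The equilibrium measure of the Julia set of $f_t$ has potential $\lambda_t$, and $\lambda_t$ vanishes on its support, see Section~6.5~\cite{Ransford}. So the integrand of $\mm(P)$ is the integral of $\log|P(t,\cdot)|$ against this measure. We conclude that
\begin{equation}
  \label{eq:bounded}
  \mm(A)\le\mm(P)\le\Lambda\quad\text{for every divisor $A$ of $P$.}
\end{equation}

The next lemma is an arithmetic B\'ezout inequality.

\begin{lemma}
  \label{lem:bezout}
  Let $A$ be a product of curves, none of which divides the $\Lambda$-bounded polynomial $Q$. Let $Z\subset\IQbar^2$ be a finite set of common zeros of $A$ and $Q$ that is stable under $\mathrm{Gal}(\IQbar/\IQ)$. Suppose that the first coordinates of its points are conjugate to $b$. Then
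  \[
    \#Z\,\max\{\log 2,h(b)\}\le(\deg Q)\,\mm(A)+(\deg A)\,\Lambda.
  \]
\end{lemma}
\begin{proof}
  The resultant $R\in\IZ[t]$ of $A$ and $Q$ with respect to $T$ is non-zero. We have $R=\pm a^{\deg Q}\prod_iQ(t,x_i(t))$. So $\mm(R)$ is at most the right-hand side of the claim.

  Let $k=\#Z/[\IQ(b):\IQ]$ be the number of points of $Z$ above $b$. As $A$ is primitive over $\IZ[t]$, we have $A(b,T)\ne 0$ and hence $k\le\deg A$. Now $R$ is the determinant of the Sylvester map $(U,V)\mapsto UA+VQ$, whose target is the space of polynomials of degree less than $\deg A+\deg Q$. At $t=b$ all polynomials in the image vanish at $k$ distinct points. So the corank is at least $k$, and $R$ vanishes at $b$ to order at least $k$. The lemma follows from (\ref{eq:minpoly}).
\end{proof}

\subsection{Proof of Proposition~\ref{prop:curves}}

Let $\Delta=\deg A$. We assume $\mm(A)<(2\Delta)^{-c_2}$ with $c_2$ large and derive a contradiction. As $\mm(A)<\log 2$, the leading coefficient of $A$ is $\pm1$ by (\ref{eq:jensen}). So we may take $A$ and all $A_j$ to be monic. The $A_j$ are pairwise distinct. Otherwise an iterate of $f$ would map the roots of some $A_j$ to roots of $A_j$, and $A$ would be preperiodic.

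We first examine the fiber $t=0$. Let $B_j=\prod_i(T-f^{(j)}(\xi_i))\in\IZ[t,T]$, where the $\xi_i$ are the roots of $A$. For fixed $z$, the value $\log|B_j(0,z)|$ is at most the mean of $\log|B_j(t,z)|$ over $|t|=2$. We average over $|z|=1$ and use Jensen's Formula to find
\[
  d^j\sum_i\log^+|x_i(0)|\le\int_{|t|=2}\sum_i\log^+\bigl|f_t^{(j)}(x_i(t))\bigr|.
\]
We divide by $d^j$ and let $j\to\infty$. It follows that the classical logarithmic Mahler measure of $A(0,T)$ is at most $\mm(A)$.

By Dobrowolski's Theorem~\cite{Dobrowolski}, the logarithmic Mahler measure of a polynomial of degree $\Delta$ in $\IZ[T]$ is either $0$ or $\gg(\log 3\Delta)^{-3}$. So by Kronecker's Theorem each root of $A(0,T)$ is $0$ or a root of unity. Set $j_0=1+\lceil\log_2\Delta\rceil$. No prime appears with exponent greater than $j_0$ in the order of a root of unity of degree at most $\Delta$. Hence for $j\ge j_0$ the non-zero roots of $A_j(0,T)$ are roots of unity of order coprime to $d$.

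Let $N\ge 2$ be an integer. Let $\Sigma$ be the set of roots of $A_{j_0}\cdots A_{j_0+N-1}$ and $q=\#\Sigma$, so $N\le q\le N\Delta$. We set
\[
  R=\prod_{\substack{x,y\in\Sigma\\x\ne y}}(x-y)\in\IZ[t]\smallsetminus\{0\}
\]
and claim that $t^{q(N-1)}$ divides $R$. To prove this we extend the $t$-adic valuation to the algebraic closure of $\IQ(t)$.

\medskip\noindent\textbf{Case 1.} We have $A(0,T)=T^\Delta$.

The roots of $A$ have valuation at least $1/\Delta$. If $x$ has valuation $\nu$, then $f(x)$ has valuation at least $\min\{d\nu,1\}$. So all elements of $\Sigma$ have valuation at least $1$. Thus $t^{q(q-1)}$ divides $R$.

\medskip\noindent\textbf{Case 2.} The polynomial $A(0,T)$ has a non-zero root.

Let $j\ge j_0$ and suppose that $f$ is not injective on the roots of $A_j$. The Galois group is transitive on these roots. So for every root $x$ there is a $d$-th root of unity $\zeta\ne 1$ such that $\zeta x$ is a root too. We choose $x$ with non-zero reduction. The reductions of $x$ and $\zeta x$ both have order coprime to $d$, which is impossible.

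So $f$ is injective on the roots of $A_j$. The $d$-th power map permutes the primitive roots of unity of any given order coprime to $d$. Therefore $A_{j+1}(0,T)=A_j(0,T)$. Thus our $N$ curves have degree $q/N$ and are congruent modulo $t$. The resultant of any two of them is divisible by $t^{q/N}$. The product of these resultants over all ordered pairs divides $R$, and the claim follows.

\medskip

The claim and (\ref{eq:jensen}) give $\mm(R)\ge q(N-1)\log 2$. For an upper bound we integrate Proposition~\ref{prop:disc} over $|t|=2$, where $\rho(t)\le 2$. Lemma~\ref{lem:iterate} gives $\mm(A_j)\le d^j\mm(A)$. After dividing by $q$ we obtain
\[
  (N-1)\log 2\le 2Nd^{j_0+N}\mm(A)+2c_1\log(2N\Delta).
\]
There is $N\ll\log(2\Delta)$ for which the left-hand side exceeds the last term by $2$ or more. Then $\mm(A)\ge N^{-1}d^{-j_0-N}$. This is a contradiction if $c_2$ is large enough. \qed

\medskip

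We will use the proposition in the following form.

\begin{corollary}
  \label{cor:curves}
  Let $A$ be a curve and $\Lambda\ge 1$. Suppose $\mm(A_j)\le\Lambda$ for some $j\ge c_3\log(2\Lambda\deg A)$. Then $A$ is preperiodic. If moreover $A(b,\alpha)=0$, then $\alpha$ is preperiodic under $f_b$, and its orbit is no larger than the orbit of a root of $A$.
\end{corollary}
\begin{proof}
  Lemma~\ref{lem:iterate} gives $\mm(A)\le d^{-j}\Lambda\deg A$. So $A$ is preperiodic by Proposition~\ref{prop:curves} if $c_3$ is large enough. Say its roots have preperiod length $m$ and period length $n$. Then $A$ divides $f^{(m+n)}-f^{(m)}$ in $\IZ[t,T]$, and we specialize at $(b,\alpha)$.
\end{proof}

\section{Constructing the Auxiliary Polynomial}
\label{sec:runge}

In this section we use Runge's method to construct a polynomial that vanishes at a point of small height. Its degree and its size do not depend on $h(b)$.

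\begin{proposition}
  \label{prop:runge}
  Let $b,\alpha\in\IQbar$, $s=s(b)$, and $D=[\IQ(b,\alpha):\IQ]$. Suppose
  \[
    h(b)\ge c_4\log(2sD)\quad\text{and}\quad\hat h_b(\alpha)\le h(b)(2sD)^{-c_4}.
  \]
  Then there is a $c_5\log(2sD)$-bounded polynomial $P\in\IZ[t,T]$ with $\deg P\le 8d^3sD$ and $P(b,\alpha)=0$.
\end{proposition}

\subsection{Itineraries and Power Series}

Let $U$ and $Y$ be independent variables and let $k\ge 1$. An \emph{itinerary} is a tuple $(\zeta_0,\ldots,\zeta_{k-1})$ of $d$-th roots of unity. It determines power series $Y_k,\ldots,Y_0$ by
\begin{equation}
  \label{eq:Yj}
  Y_k=Y\quad\text{and}\quad Y_j=\zeta_j\bigl(1+U^{d-1}Y_{j+1}\bigr)^{1/d},
\end{equation}
where the root is given by the binomial series. They satisfy
\begin{equation}
  \label{eq:formalorbit}
  f_t(Y_j/U)=Y_{j+1}/U\quad\text{for}\quad t=-U^{-d}.
\end{equation}
Let $\mathcal O$ be the ring generated by the $d$-th roots of unity.

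\begin{lemma}
  \label{lem:series}
  For each itinerary and each $j\in\{0,\ldots,k\}$ the following hold.
  \begin{enumerate}
  \item[(i)] The series $Y_j$ lies in $\mathcal O[Y][[U/d^2]]$.
  \item[(ii)] Modulo $U^{k-j}$ it is independent of $Y$.
  \item[(iii)] Under any complex embedding it converges for $|U|\le 1/4$ and $|Y|\le 2$, and there we have $|Y_j|\le 2$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The coefficient of $X^n$ in $(1+d^2X)^{1/d}$ is
  \[
    \binom{1/d}{n}d^{2n}=\frac{d^n}{n!}\prod_{i=0}^{n-1}(1-id).
  \]
  The left-hand side is integral at the primes that do not divide $d$. The right-hand side is integral at those that do. So $(1+d^2X)^{1/d}\in\IZ[[X]]$. All three claims now follow from (\ref{eq:Yj}) by descending induction on $j$. For (iii) note that $|U^{d-1}Y_{j+1}|\le 1/2$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:runge}}

Let $\ell$ be the least integer with $d^\ell\ge 8d^2sD$. So $d^\ell<8d^3sD$ and $\ell\ll\log(2sD)$. We set
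\[
  H=2d\ell\quad\text{and}\quad k=2H+\ell .
\]
As $h(b)>0$ we can fix $u\in\IQbar$ with $b=-u^{-d}$. The numbers $y_j=u\alpha_j$ satisfy $y_j^d=1+u^{d-1}y_{j+1}$.

Let $v$ be a place of $L=\IQ(b,\alpha)$. We set $r_v=1/4$ if $v$ is archimedean and $r_v=|d|_v^2$ if not. Then $\kappa_v=-\log r_v$ satisfies $\kappa_v\ge\delta_v$ and $\sum_vn_v\kappa_v=\log(4d^2)$. We call $v$ \emph{slow} if
\[
  |u|_v<r_v\quad\text{and}\quad|y_k|_v\le 2^{\delta_v}.
\]
At a slow place we have $|b|_v>1$. So there are at most $sD$ slow places.

Let $v$ be slow. By Lemma~\ref{lem:series} the series of all itineraries converge $v$-adically at $(u,y_k)$. Two $d$-th roots of the same number differ by a $d$-th root of unity. So we can choose $\zeta_{k-1},\ldots,\zeta_0$ in turn such that $y_j=Y_j(u,y_k)$ for all $j$. We call this tuple the itinerary of $v$.

Our polynomial will have the shape
\[
  P=\sum_{a=0}^{\ell-1}\ \sum_{i=0}^{d^\ell-1}x_{a,i}\,t^af_t^{[i]}\quad\text{with}\quad x_{a,i}\in\IZ .
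\]
It is non-zero as soon as one $x_{a,i}$ is, and $\deg P$ is the largest $i$ that occurs. We write $\|P\|=\sum|x_{a,i}|$. For an itinerary we consider
\[
  \Phi=U^HP(-U^{-d},Y_0/U).
\]
By (\ref{eq:formalorbit}), the coefficient of $x_{a,i}$ in $\Phi$ is
\begin{equation}
  \label{eq:term}
  \pm\,U^{H-da-\sum_ji_j}\prod_{j<\ell}Y_j^{i_j}.
\end{equation}
The exponent of $U$ is non-negative. So (\ref{eq:term}) lies in $\mathcal O[Y][[U/d^2]]$. It is independent of $Y$ modulo $U^{2H}$, and it is bounded by $2^{d\ell}$ on the complex polydisk of Lemma~\ref{lem:series}(iii).

We require that $\Phi\equiv 0$ modulo $U^{2H}$ for the itinerary of each slow place. These are at most $2HsD$ linear equations in $\ell d^\ell$ unknowns over a field of degree at most $d$. After multiplying by $d^{4H}$ their coefficients lie in $\mathcal O$. By Cauchy's estimate, all conjugates of these coefficients are at most $d^{4H}4^{2H}2^{d\ell}$ in modulus. We have
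\[
  d\cdot 2HsD=4d^2sD\ell\le\tfrac12\ell d^\ell .
\]
So Lemma~\ref{lem:siegel} provides a non-zero solution with $\log\|P\|\ll\ell$.

For any absolute value, (\ref{eq:monomial}) implies
\begin{equation}
  \label{eq:generalbound}
  \log|P(t,z)|\le(\deg P)\lambda_t(z)+2d\ell\rho(t)+\delta\log\|P\|.
\end{equation}
In particular, $P$ is $c_5\log(2sD)$-bounded.

It remains to show $P(b,\alpha)=0$. We claim that every place $v$ of $L$ satisfies
\begin{equation}
  \label{eq:localclaim}
  \log|P(b,\alpha)|_v\le-\log^+|b|_v+c_6\ell\bigl(d^k\lambda_{b,v}(\alpha)+\kappa_v\bigr).
\end{equation}

\medskip\noindent\textbf{Case 1.} The place $v$ is slow.

Here $u^HP(b,\alpha)=\Phi(u,y_k)$ for the itinerary of $v$. If $v$ is archimedean, the Schwarz Lemma gives $|\Phi(u,y_k)|_v\le|4u|_v^{2H}2^{d\ell}\|P\|$. If not, the integrality of $\Phi$ gives $|\Phi(u,y_k)|_v\le|u/d^2|_v^{2H}$. As $|u|_v^H=|b|_v^{-2\ell}$, we get (\ref{eq:localclaim}) either way.

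\medskip\noindent\textbf{Case 2.} The place $v$ is not slow.

If $|u|_v\ge r_v$, then $\log^+|b|_v\le d\kappa_v$. Otherwise $|b|_v>1$ and $|y_k|_v>2^{\delta_v}$, which means $\log|\alpha_k|_v>\rho_v(b)$. Then Lemma~\ref{lem:escape} gives $\frac1d\log|b|_v\le\lambda_{b,v}(\alpha_k)=d^k\lambda_{b,v}(\alpha)$. So in both situations
\[
  \log^+|b|_v\le d\bigl(d^k\lambda_{b,v}(\alpha)+\kappa_v\bigr),
\]
and (\ref{eq:localclaim}) follows from (\ref{eq:generalbound}).

\medskip

Suppose $P(b,\alpha)\ne 0$. The product formula and (\ref{eq:localclaim}) yield
\[
  h(b)\ll\ell\bigl(d^k\hat h_b(\alpha)+1\bigr).
\]
We have $d^k\le(8d^3sD)^{4d+1}$. So this contradicts the hypothesis if $c_4$ is large enough. \qed

\section{Lifting the Frobenius Map}
\label{sec:frobenius}

In this section $d$ is a power of a prime $p$. We prove two lower bounds that are useful when $h(b)$ is small. The first one is a variant of Mello's theorem~\cite{Mello}. It is weaker in $D$, but it keeps track of $h(b)$. The constants of the second one do not depend on the field $\IQ(b)$.

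\begin{proposition}
  \label{prop:fixedfield}
  Let $b\in\IQbar$ be integral at a place $v_0$ of $\IQ(b)$ above $p$. Let $\alpha$ be wandering and $D=[\IQ(b,\alpha):\IQ]$. Then
  \[
    -\log\hat h_b(\alpha)\le c\Bigl(\log(2D)+\sqrt{h^*(b)\log(2Dh^*(b))}\Bigr),
  \]
  where $c$ depends only on $d$ and $[\IQ(b):\IQ]$.
\end{proposition}

\begin{proposition}
  \label{prop:family}
  Let $b$ be an algebraic integer, let $\alpha$ be wandering, and let $D=[\IQ(b,\alpha):\IQ]$. If $\ell$ is an integer with $\ell\ge\max\{c_7\log(2D),h^*(b)\}$, then $-\log\hat h_b(\alpha)\le c_8\ell^9$.
\end{proposition}

We use the following observation in both proofs. Let $v$ be a finite place of $\IQ(b,\alpha)$ with $|b|_v\le 1<|\alpha|_v$. Then $\lambda_{b,v}(\alpha)=\log|\alpha|_v$, and so
\begin{equation}
  \label{eq:nonintegral}
  \hat h_b(\alpha)\ge n_v\log|\alpha|_v\ge\frac{\log 2}{D}.
\end{equation}

\subsection{Parameters in a Fixed Field}

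\begin{lemma}
  \label{lem:contract}
  Consider a $p$-adic absolute value on $\IQbar$ and $b,x,y$ of absolute value at most $1$. Suppose $|x-y|\le p^{-1/E}$ with $E\ge 1$. Then
  \[
    \bigl|f_b^{(n)}(x)-f_b^{(n)}(y)\bigr|\le p^{-n+\log_2E}\quad\text{for all }n\ge 0.
  \]
\end{lemma}
\begin{proof}
  The prime $p$ divides $\binom di$ for $0<i<d$. So if $|x-y|\le p^{-\nu}$ with $\nu\ge 0$, then $|x^d-y^d|\le p^{-\min\{2\nu,\nu+1\}}$. After $\lceil\log_2E\rceil$ steps the exponent $\nu$ is at least $1$. Each further step increases it by $1$ or more.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fixedfield}]
  Let $F=\IQ(b)$ and let $X$ be the set of conjugates of $\alpha$ over $F$. We extend $v_0$ to $\IQbar$. By (\ref{eq:nonintegral}) we may assume that the elements of $X$ are integral at $v_0$.

  Let $\mathfrak f$ be the residue degree of $v_0$ and $r=p\mathfrak f$. As in Section~5~\cite{HS} we have
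  \[
    f_b^{(r)}\equiv T^{d^r}+\sum_{i=0}^{r-1}b^{d^i}\equiv T^{d^r}
  \]
  modulo the maximal ideal, because the terms of the sum repeat with period $\mathfrak f$. The $d^r$-th power map fixes the residue field of $v_0$. So $f_b^{(r)}$ permutes the residue classes that meet $X$. Given $x\in X$ and $i,j\ge 0$, there is therefore $x'\in X$ with $|f_b^{(ir)}(x)-f_b^{(jr)}(x')|_{v_0}<1$. This difference has degree at most $D^2$ over $\IQ$. So its absolute value is at most $p^{-1/D^2}$.

  Let $N\ge 4\log_2(2D)$ be an integer. We set
  \[
    \Sigma=\bigcup_{j=0}^{N-1}f_b^{(N+jr)}(X)\quad\text{and}\quad q=\#\Sigma\le ND .
  \]
  The $N$ sets are disjoint, since points in different sets have different canonical heights. By Lemma~\ref{lem:contract}, each point of $\Sigma$ is within $p^{-N/2}$ of a point in each of the other $N-1$ sets. So $R=\prod_{x\ne y}(x-y)\in F^\times$, where $x$ and $y$ run over $\Sigma$, satisfies
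  \[
    \log|R|_{v_0}\le-\tfrac12qN(N-1)\log p .
  \]
  At the other places of $F$ we use Proposition~\ref{prop:disc}. We apply the product formula and divide by $q$ to get
  \[
    \frac{N(N-1)\log p}{2[F:\IQ]}\le 2\sum_{x\in\Sigma}\hat h_b(x)+2c_1h^*(b)\log(2ND).
  \]
  Now take
  \[
    N=\Bigl\lceil c'\Bigl(\log(2D)+\sqrt{h^*(b)\log(2Dh^*(b))}\Bigr)\Bigr\rceil
  \]
  with $c'$ large in terms of $d$ and $[F:\IQ]$. Then the left-hand side exceeds the last term by $2$ or more. Hence $1\le NDd^{N(r+1)}\hat h_b(\alpha)$. The proposition follows as $r\le p[F:\IQ]$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:family}}

Let $N=\lceil c_9\ell^9\rceil$ with $c_9$ large. We assume $\hat h_b(\alpha)\le d^{-2N}$ and derive a contradiction. By (\ref{eq:nonintegral}), $\alpha$ is an algebraic integer. We write $h^*=h^*(b)$.

The fields $\IQ(b,\alpha_j)$ decrease with $j$, and they change at most $\log_2D\le\ell$ times. So there is an interval of integers $I\subset\{\ell,\ldots,N\}$ with
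\begin{equation}
  \label{eq:interval}
  \#I\ge\frac{N-\ell}{\ell+1}
\end{equation}
on which their degree over $\IQ$ has a constant value $D'$. Let $j_0=\min I$.

We fix a fixed point $\theta$ of $f_b$. It is an algebraic integer of degree at most $d$ over $\IQ(b)$. We set $w_j=\alpha_j-\theta$ and
\[
  g=(W+\Theta)^d-\Theta^d\in\IZ[\Theta,W].
\]
Then $w_{j+1}=g(\theta,w_j)$. We iterate $g$ in the variable $W$ and define $g^{[i]}$ as in Section~\ref{sec:local}. The polynomial $g-W^d$ is divisible by $p$ and has degree less than $d$ in $\Theta$. This has two consequences. First,
\begin{equation}
  \label{eq:frob}
  w_j\equiv w_0^{d^j}\pmod p
\end{equation}
in the ring of algebraic integers. Second, $g$ has Gauss norm at most $1$ on the $p$-adic polydisk
\begin{equation}
  \label{eq:polydisk}
  |\Theta|\le p^{1/d},\quad|W|\le 1 .
\end{equation}
The same then holds for all $g^{[i]}$. It is important that the first radius exceeds $1$.

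\begin{lemma}
  \label{lem:extrapolate}
  There is a non-zero $P=\sum_{i<M}x_ig^{[i]}$ with $x_i\in\IZ$ such that $P(\theta,w_j)=0$ for all $j\in I$, and such that
  \[
    M\le d^\ell,\quad M\ll D'\ell^6,\quad\text{and}\quad\log\sum_i|x_i|\ll\ell h^*.
  \]
\end{lemma}
\begin{proof}
  We set $\mu=\lceil c_{10}\ell h^*\rceil$ and $M=2dD'\mu^3$. The constant $c_{10}\ge 1$ is fixed at the end, and the implicit constants in this proof do not depend on it. Once it is fixed, we take $c_7$ so large that $d^\ell\ge\max\{M,(dD)^2\}$. This is possible as $h^*\le\ell$.

  Let $v$ be an archimedean place of $L=\IQ(\theta,\alpha)$ and set
  \[
    B_v=2\exp\bigl(\lambda_{b,v}(\alpha_{2N})+\rho_v(b)\bigr)\ge 4 .
  \]
  By Lemma~\ref{lem:escape}, $B_v$ bounds $|\theta|_v$ and $|w_0|_v,\ldots,|w_{2N}|_v$. As $\hat h_b(\alpha_{2N})\le 1$, we have $\sum_{v\mid\infty}n_v\log B_v\ll h^*$.

  On the complex polydisk of radius $2B_v$, the polynomial $g$ has Lipschitz constant at most $B_v^{c_{11}}$ for the maximum norm. Suppose $(\Theta,W)$ is within $B_v^{-c_{11}\ell}$ of $(\theta,w_{j_0})$. By induction we find $|g^{(j)}(\Theta,W)-w_{j_0+j}|_v\le B_v^{c_{11}(j-\ell)}\le 1$ for $j\le\ell$. So $|g^{[i]}(\Theta,W)|_v\le(2B_v)^{d\ell}$ for $i<M$. By Cauchy's estimate, the Taylor coefficients of $g^{[i]}$ at $(\theta,w_{j_0})$ of order less than $\mu$ are at most $B_v^{c_{12}\ell\mu}$ in modulus.

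  These Taylor coefficients are integers of a field of degree at most $dD'$. We ask that $P$ vanishes to order at least $\mu$ at $(\theta,w_{j_0})$. We apply Lemma~\ref{lem:siegel} with $E=\mu^2$ and $\eta\ll\ell\mu h^*$. The fraction in that lemma is at most $1/\mu$. So there is a non-zero solution with $\log\sum_i|x_i|\ll\ell h^*$.

  Now let $j\in I$ and let $v$ be a place of $L$ above $p$. The minimal polynomial of $w_0$ over $\IZ$ vanishes at $w_0^{d^{j-j_0}}$ modulo $p$. So there is $\sigma\in\mathrm{Gal}(\IQbar/\IQ)$ such that $\varepsilon=\sigma(w_0)-w_0^{d^{j-j_0}}$ satisfies $|\varepsilon|_v<1$. The degree of $\varepsilon$ is at most $(dD)^2\le d^{j_0}$. Hence $|\varepsilon|_v^{d^{j_0}}\le 1/p$. By (\ref{eq:frob}) we have $\sigma(w_{j_0})-w_j\equiv\varepsilon^{d^{j_0}}$ modulo $p$. Therefore
  \[
    |w_j-\sigma(w_{j_0})|_v\le 1/p\quad\text{and}\quad|\theta-\sigma(\theta)|_v\le 1 .
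  \]
  As $P$ has rational coefficients, it vanishes to order at least $\mu$ at the conjugate point too. So
  \[
    P=\sum_{m+n\ge\mu}a_{m,n}(\Theta-\sigma(\theta))^m(W-\sigma(w_{j_0}))^n .
  \]
  The bound on the polydisk (\ref{eq:polydisk}) gives $|a_{m,n}|_v\le p^{-m/d}$. We conclude $|P(\theta,w_j)|_v\le p^{-\mu/d}$.

  At the other finite places $|P(\theta,w_j)|_v\le 1$. At an archimedean place we have $|P(\theta,w_j)|_v\le B_v^{d\ell}\sum_i|x_i|$. If $P(\theta,w_j)\ne 0$, then the product formula gives $\mu\ll\ell h^*$. This is false if $c_{10}$ is large enough.
\end{proof}

We return to the variables $t$ and $T$ by taking a norm. Let
\[
  Q=\prod_\vartheta P(\vartheta,T-\vartheta)\in\IZ[t,T],
\]
where $\vartheta$ runs over the $d$ roots of $X^d-X+t$. Then $\deg Q\le dM$, the leading coefficient of $Q$ is a non-zero integer, and $Q(b,\alpha_j)=0$ for all $j\in I$. We have $g^{(j)}(\vartheta,z-\vartheta)=f_t^{(j)}(z)-\vartheta$, and the $\vartheta$ are bounded for $|t|=2$. So by Lemma~\ref{lem:escape} the polynomial $Q$ is $\Lambda$-bounded for some $\Lambda$ with $1\le\Lambda\ll\ell h^*$.

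Let $A^*$ be the product of the curves that divide $Q$ but not $Q\circ f$, each taken once. We call $j\in I\smallsetminus\{\max I\}$ \emph{bad} if $A^*(b,\alpha_j)=0$, and \emph{good} if not. For bad $j$, the $D'$ conjugates of $(b,\alpha_j)$ are common zeros of $A^*$ and $Q\circ f$. Different $j$ give disjoint sets of conjugates, because the canonical height is Galois invariant and $\alpha$ is wandering. By Lemma~\ref{lem:bezout} and (\ref{eq:bounded}), the number of bad indices is
\[
  \ll\frac{M\Lambda}{D'h^*}\ll\ell^7 .
\]

Let $J=\lceil c_3\log(2\Lambda dM)\rceil$, so $J\ll\ell$. If $c_9$ is large enough, then (\ref{eq:interval}) shows that there are $J$ consecutive good indices $i,\ldots,i+J-1$. Let $A$ be an irreducible factor of $Q$ that vanishes at $(b,\alpha_i)$. It is a curve, as the leading coefficient of $Q$ is constant.

Suppose that $A_j$ divides $Q$ for some $j<J$. It vanishes at $(b,\alpha_{i+j})$ and $i+j$ is good. So $A_j$ divides $Q\circ f$, and $A_{j+1}$ divides $Q$ by (\ref{eq:divides}). By induction $A_J$ divides $Q$, hence $\mm(A_J)\le\Lambda$. Corollary~\ref{cor:curves} now implies that $\alpha_i$ is preperiodic. This is the desired contradiction. \qed

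\section{Proof of Main Results}
\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
  We assume (\ref{eq:large}) and $\hat h_b(\alpha)<h(b)(2sD)^{-c}$ with $c$ large. We must show that (ii) holds. Let $D_j=[\IQ(b,\alpha_j):\IQ]$, so $D_{j+1}\le D_j\le D$. We set
  \[
    \Lambda=\max\{1,c_5\log(2sD)\}\quad\text{and}\quad J=\lceil c_3\log(16d^3sD\Lambda)\rceil .
  \]
  Then $J\ll\log(2sD)$. As $\hat h_b(\alpha_j)=d^j\hat h_b(\alpha)$ and $c$ is large, Proposition~\ref{prop:runge} applies to each of $\alpha_0,\ldots,\alpha_J$. It gives $\Lambda$-bounded polynomials $P_j$ with
  \[
    \deg P_j\le 8d^3sD_j\quad\text{and}\quad P_j(b,\alpha_j)=0 .
  \]

  Let $A$ be an irreducible factor of $P_0$ with $A(b,\alpha)=0$. By (\ref{eq:bounded}) and (\ref{eq:large}) we have $\mm(A)\le\Lambda<h(b)$. So $A\notin\IZ[t]$ by (\ref{eq:minpoly}), and $A$ is a curve.

  We claim that $A_j$ divides $P_j$ for all $j\le J$. Suppose that this holds for some $j<J$ and fails for $j+1$. By (\ref{eq:divides}), $A_j$ does not divide $P_{j+1}\circ f$. Both polynomials vanish at the $D_j$ conjugates of $(b,\alpha_j)$. So Lemma~\ref{lem:bezout} and (\ref{eq:bounded}) give
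  \[
    D_j\,h(b)\le d(\deg P_{j+1})\Lambda+(\deg P_j)\Lambda\ll D_j\,s\log(2sD).
  \]
  The factor $D_j$ cancels, and we obtain a contradiction to (\ref{eq:large}). This proves the claim.

  In particular $\mm(A_J)\le\Lambda$. By Corollary~\ref{cor:curves}, both $A$ and $\alpha$ are preperiodic. Moreover, $\preper(\alpha)+\per(\alpha)\le m+n$, where $m$ and $n$ are the preperiod and period lengths of a root $\xi$ of $A$.

  The degree of $\xi$ over $\IC(t)$ is known. Let $\nu(n)=\sum_{e\mid n}\mu(n/e)d^e$, where $\mu$ is the M\"obius function, and note that $\nu(n)\ge d^n/2$. If $m=0$, the degree is $\nu(n)$ by the irreducibility theorem of Bousch~\cite{Bousch} for $d=2$, and of Lau--Schleicher~\cite{LS} and Morton~\cite{Morton} in general. If $m\ge 1$, it is $d^{m-1}\nu(n)$ by a theorem of Gao~\cite{Gao}. See also the account of Doyle and Poonen~\cite{DP}. In both cases
  \[
    \tfrac12d^{m+n-1}\le\deg A\le 8d^3sD,
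  \]
  and (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  If (\ref{eq:large}) holds, then $h(b)\ge 1$ and we use Theorem~\ref{thm:large}(i). Otherwise $h^*(b)\ll s\log(2sD)$, and hence $\log(2Dh^*(b))\ll\log(2sD)$. By Proposition~\ref{prop:fixedfield},
  \[
    \log h^*(b)-\log\hat h_b(\alpha)\le c\sqrt s\log(2sD)
  \]
  with $c$ depending only on $d$ and $[\IQ(b):\IQ]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integers}]
  This is the case $\IQ(b)=\IQ$ and $s=1$ of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allintegers}]
  Here $s=1$. If (\ref{eq:large}) holds, then Theorem~\ref{thm:large}(i) gives a stronger bound. Otherwise $h^*(b)\ll\log(2D)$. So Proposition~\ref{prop:family} applies with some $\ell\ll\log(2D)$. It yields
  \[
    \log h^*(b)-\log\hat h_b(\alpha)\le\log\ell+c_8\ell^9\ll(\log 2D)^9.\qedhere
  \]
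\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:preper}]
  Again $s=1$. If (\ref{eq:large}) fails, then $2D>|b|^{1/c}$. If it holds, we use Theorem~\ref{thm:large}(ii).
\end{proof}

\section{Examples}
\label{sec:examples}

The factor $h(b)$ in our bounds cannot be improved. Let $b\in\IZ$ with $|b|\ge 3$. If $|z|\ge|b|$, then $2|z|\le|f_b(z)|\le 2|z|^d$. So $b=f_b(0)$ is wandering and $\hat h_b(b)\le\log(2|b|)$. A root $\alpha$ of $f_b^{(n)}$ is wandering and has degree $D\le d^n$. It satisfies
\[
  \hat h_b(\alpha)\le\frac{\log(2|b|)}{d^{n+1}}\le\frac{\log(2|b|)}{dD}.
\]
So (\ref{eq:hybrid}) would be optimal in both $h(b)$ and $D$.

The first term in Corollary~\ref{cor:preper} is optimal up to the factor $16d^4$. Indeed, a point with preperiod length $m$ and period length $n$ is a root of $f_b^{(m+n)}-f_b^{(m)}$. The second term cannot be omitted. As Habegger and Schmidt point out, a root of unity of order $3^k$ is periodic under $T^2$, and its period length equals its degree.

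Finally, consider $T^6+b$ with $b\in\IZ$. It does not lift the Frobenius map at any prime, so the results of~\cite{HS} and~\cite{Mello} do not apply to it. Theorem~\ref{thm:large} gives a polynomial lower bound for all wandering points of degree $D\le\frac12|b|^{1/c}$. We do not know how to prove one for larger $D$.

\end{document}
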